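# Exact Common Information of Gaussian Sources With Many Terminals

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how much shared randomness separate terminals need to generate independent copies of a multivariate normal vector exactly. This rate, the exact common information, has so far been determined only for two terminals. We give a finite-dimensional formula for every nondegenerate Gaussian source with at most four terminals, each of arbitrary dimension. The formula also holds for any number of terminals when the conditional independence graph is bipartite or has maximum degree at most three. It minimizes, over all decompositions of the source into a Gaussian latent effect and independent noise, the sum of a log-determinant and a semidefinite coupling penalty. We then show that no computable formula covers all covariance matrices: the exact common information of a Gaussian vector with rational covariance is uncomputable. In particular, Gaussian latent effects are not always optimal. The rate nevertheless always lies within a factor of two of Wyner's common information, which is the value of a convex program.

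## 1 Introduction

Dependence among many measurements is commonly explained by a latent variable that makes them conditionally independent. Common information measures how large that variable must be. In the formulation of Wyner (1975), separate terminals receive a shared random message and must approximately reproduce a prescribed joint law. Kumar, Li and El Gamal (2014) require the law to be reproduced exactly, and Li and El Gamal (2017) pose the exact problem for any number of continuous variables. We consider the basic continuous case, the multivariate normal distribution.

For this case the approximate problem is well understood. Wyner's common information of any number of Gaussian variables is the value of a log-determinant program (Liu et al., 2017). The exact rate has remained open beyond two terminals.

Existing results on the exact problem are of two kinds: general bounds and two-terminal formulas. Li and El Gamal (2017) use dyadic decompositions to handle $k$ scalar variables with a log-concave density. Their upper and lower bounds differ by $k^2\log_2 e+9k\log_2 k$ bits. Yu and Tan (2020) show that exactness carries a penalty given by an optimal coupling, and they conjecture the rate
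$$\frac12\log\frac{1+\rho}{1-\rho}+\frac{\rho}{1+\rho}$$
for a Gaussian pair with correlation $\rho\ge0$. Yu (2026a) proves this conjecture using the transport inequality of Fathi (2018). Yu (2026b) then proves that the Yu–Tan bound is additive for two terminals, which also reduces two Gaussian vectors to the scalar case.

Additional terminals bring a new difficulty. The additivity proof reads the letters of one terminal forwards and those of the other backwards, and there is no third direction. Nakamura and Tsuji (2024) and Courtade and Wang (2025) show that multimarginal versions of Fathi's inequality are saturated by Gaussian measures. Those measures may still correlate different letters, so the resulting optimization grows with the block length.

We show that this growth can be removed for a large class of sources and cannot be removed in general. Theorem 1 gives a single-letter formula for all Gaussian sources with at most four terminals, and for all Gaussian graphical models on bipartite graphs or graphs of maximum degree three. Theorem 2 shows that approximating the rate for arbitrary covariance matrices would decide the halting problem. Its proof uses $\mathrm{MIP}^*=\mathrm{RE}$ (Ji et al., 2020). Related hardness results concern the common information of finite sources (Bruno and Vaccaro, 2026) and the capacity of Gaussian networks (arXiv:2612.51166). We use neither.

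Section 2 sets up the framework and states the results. Section 3 constructs the source used for Theorem 2, Section 4 gives examples, and Section 5 concludes. All proofs are in the Supplementary Materials.

## 2 Gaussian Exact Common Information Framework

Let $X=(X_1,\dots,X_k)\sim N(0,\Sigma)$ with $\Sigma\succ0$. Terminal $i$ generates $X_i\in\mathbb R^{d_i}$, and $d=\sum_i d_i$. Let $X^n$ consist of $n$ independent copies of $X$, with coordinates grouped by terminal. The *common entropy* $G(X^n)$ is the infimum of $H(W)$ over discrete $W$ such that $X_1^n,\dots,X_k^n$ are conditionally independent given $W$. It is subadditive in $n$, and the *exact common information* is
$$T(\Sigma)=\lim_{n\to\infty}G(X^n)/n .$$
Logarithms are natural from now on.

For a matrix $A$, let $A^\circ$ be its block-diagonal part, with one block per terminal. Let $A^{(n)}=A\otimes I_n$. Put
$$K=\Sigma^{-1},\qquad B=K-K^\circ .$$
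Let $\mathcal D_n$ be the set of positive definite block-diagonal matrices with block sizes $nd_1,\dots,nd_k$. For $D\in\mathcal D_n$, define the *coupling penalty*
$$
\begin{aligned}
S_n(D)&=\max\{\operatorname{tr}(B^{(n)}C): C\succeq0,\ C^\circ=D\}\\
&=\min\{\operatorname{tr}(\Gamma D):\Gamma=\Gamma^\circ,\ \Gamma\succeq B^{(n)}\}.
\end{aligned}\tag{1}
$$
These semidefinite programs are dual and strictly feasible, so their values agree and are attained. Taking $C=D$ shows that $S_n(D)\ge0$.

Our upper bounds come from models of the form
$$X^n=Y+\epsilon,\qquad \epsilon\sim N(0,D_0),\quad D_0\in\mathcal D_n. \tag{2}$$
Here $Y_1,\dots,Y_k$ are conditionally independent given a latent variable $U$, and $\epsilon$ is independent of $(Y,U)$. The variable $U$ need not be discrete or Gaussian.

**Proposition 1.** *Under model (2),*
$$nT(\Sigma)\le I(X^n;U)+\tfrac12\,\mathbb E\,S_n\{\operatorname{Cov}(X^n\mid U)\}.$$

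**Proposition 2.** *For every $d\times d$ matrix $\Lambda\succeq0$,*
$$2T(\Sigma)\ge\log\det\Sigma-\operatorname{tr}(\Lambda\Sigma)+\inf_{n\ge1}\ \inf_{D\in\mathcal D_n}\frac{\operatorname{tr}(\Lambda^{(n)}D)+S_n(D)-\log\det D}{n}.$$

Both propositions build on the two-terminal arguments of Yu and Tan (2020). The main issue is the infimum over $n$ in Proposition 2.

### 2.1 Exact Common Information Under Gaussian Latent Effects

The simplest instance of (2) has $n=1$, $D_0=D\preceq\Sigma$ and $U=Y\sim N(0,\Sigma-D)$. It leads to
$$\Phi(\Sigma)=\min_{D\in\mathcal D_1,\ D\preceq\Sigma}\ \frac12\left\{\log\frac{\det\Sigma}{\det D}+S_1(D)\right\}. \tag{3}$$
Omitting $S_1$ from (3) gives Wyner's common information, denoted $J(\Sigma)$.

The *conditional independence graph* has the terminals as vertices. It joins $i\ne j$ when the block $K_{ij}$ is nonzero.

**Assumption 1.** The conditional independence graph is bipartite, or it has maximum degree at most three.

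*Remark.* Assumption 1 holds for every $\Sigma$ when $k\le4$. It also holds for Markov chains, trees, cycles and nearest-neighbour fields on rectangular grids of any size. It restricts neither the dimensions $d_i$ nor the strength of the correlations.

**Theorem 1.** *(i) For every $\Sigma\succ0$,*
$$J(\Sigma)\le T(\Sigma)\le\Phi(\Sigma)\le\min\{2J(\Sigma),\ J(\Sigma)+d/2\}.$$

*(ii) Under Assumption 1, $T(\Sigma)=\Phi(\Sigma)$.*

*Remark.* The proof gives an optimality certificate for (3). Change coordinates within each terminal so that a candidate $D\preceq\Sigma$ becomes $I$. Under Assumption 1, the candidate is optimal if and only if there are $Z\succeq0$, $\Lambda\succeq0$ and a block-diagonal $\Gamma\succeq B$ with
$$Z^\circ=I,\qquad(\Gamma-B)Z=0,\qquad\Lambda(\Sigma-I)=0,\qquad\Gamma+\Lambda^\circ=I. \tag{4}$$
In that case $2T(\Sigma)=\log\det\Sigma+\operatorname{tr}\Gamma$.

### 2.2 Computability Analysis for General Covariance Matrices

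Without Assumption 1, a terminal may gain by keeping extra randomness private along a subspace of $\mathbb R^n$. The coupling penalty then depends on how the subspaces of different terminals overlap. The best arrangement of subspaces cannot be found algorithmically.

**Theorem 2.** *There is an algorithm that, given a Turing machine, outputs a rational matrix $\Sigma\succ0$ for a source with scalar terminals and rational numbers $t_0<t_1$ such that*

*(i) $T(\Sigma)\le t_0$ if the machine halts;*

*(ii) $T(\Sigma)\ge t_1$ if it does not.*

*Implications.* (a) No algorithm approximates $T(\Sigma)$ to a requested accuracy for all rational $\Sigma$. Hence no formula that can be evaluated to arbitrary accuracy, single-letter or otherwise, equals $T$ on all Gaussian sources. (b) The finite-dimensional program (3) can be evaluated to arbitrary accuracy, so $T(\Sigma)<\Phi(\Sigma)$ for some $\Sigma$. Thus Theorem 1 (ii) is false if Assumption 1 is simply dropped. (c) By Theorem 1 (i), a convex program still determines $T$ within a factor of two.

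## 3 Two-stage Construction

We build the source for Theorem 2 in two stages. The first converts the machine into a quadratic form on orthogonal projections. The second places that form inside a precision matrix.

For a symmetric matrix $A$ and a tuple $x=(x_g)$ in a real inner product space, write
$$A[x]=\sum_{g,h}A_{gh}\langle x_g,x_h\rangle,\qquad |x|^2=\sum_g\|x_g\|^2 .$$
On $n\times n$ matrices we use $\langle V,V'\rangle=\tau(V^\top V')$, where $\tau=\operatorname{tr}/n$. On random vectors in $\mathbb R^n$ we use $\langle\xi,\xi'\rangle=\mathbb E(\xi^\top\xi')/n$. With scalar terminals, $S_n(D)/n$ is the maximum of $B[\xi]$ over jointly distributed centered vectors with $\operatorname{Cov}(\xi_v)=D_v$ for each terminal $v$.

**Stage 1.** The following lemma is proved in Section S5.1.

**Lemma 1.** *From a Turing machine one can compute a rational symmetric $m\times m$ matrix $A$ with $\|A\|_{\rm op}\le1$ and a rational $\delta\in(0,1/16]$ with the following properties.*

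*(i) If the machine halts, then $A[\Pi]=0$ for some real orthogonal projections $\Pi_1,\dots,\Pi_m$ of a common finite size, not all zero.*

*(ii) Otherwise $A[\Pi]\ge16\delta|\Pi|^2$ for all tuples of real orthogonal projections of every finite size.*

**Stage 2.** Put $P=I-\delta A$ and $\beta=\delta^2/2$. Choose an integer $s$ with
$$\delta^{-2}+10\le\log s\le\delta^{-2}+12, \tag{5}$$
and put $N=s^2$ and $q=mN$. These choices give
$$s\ge1+1/\beta\ge1/\delta,\qquad\beta\log(1+1/\beta)\le1/4 .$$

The source has $q$ *core* terminals $a=(g,i)$, where $g\le m$ and $i\le N$. Their block of the precision matrix is
$$K_{\rm core}=\tfrac14I-\tfrac{\beta}{N}\,P\otimes\mathbf 1\mathbf 1^\top ,$$
with off-diagonal part $B_{\rm core}$.

The remaining terminals form *cells* of three. Each cell has precision block
$$K_{\rm cell}=\begin{pmatrix}67/85&9/34&0\\9/34&23/68&9/34\\0&9/34&67/85\end{pmatrix}, \tag{6}$$
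with off-diagonal part $B_{\rm cell}$. The vectors
$$\ell=(5,4,5)^\top,\qquad(1,0,-1)^\top,\qquad w=(-2,5,-2)^\top$$
are eigenvectors of $K_{\rm cell}$, with eigenvalues $1$, $67/85$ and $43/340$. Define
$$\Lambda_{\rm cell}=\ell\ell^\top/34,\qquad\Gamma_{\rm cell}=\operatorname{diag}(9,18,9)/34 .$$
Then $\Lambda_{\rm cell}^\circ+\Gamma_{\rm cell}=I$ and
$$(\Gamma_{\rm cell}-B_{\rm cell})[x]=\tfrac9{34}\big(\|x_1-x_2\|^2+\|x_3-x_2\|^2\big)\le\tfrac{27}{34}|x|^2. \tag{7}$$

The cells are divided into $q+1$ *banks* of $M$ cells each, so there are $\bar M=(q+1)M$ cells. The banks are indexed by $0$ and by the core terminals. Bank $j$ has a loading vector $b^j\in\mathbb R^q$, given by
$$b^0=(1-1/s)\mathbf 1-B_{\rm core}\mathbf 1,\qquad b^a=\mathbf e_a/s,$$
where $\mathbf e_a$ is a coordinate vector. The block of $K$ between the core and each cell of bank $j$ is $b^jw^\top/M$. Blocks between different cells are zero.

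Put $\gamma=\sum_j\|b^j\|_2^2$, which does not depend on $M$. We take $M\ge8448\gamma$, and increase it further in Section S5.5. The source is $\Sigma=K^{-1}$.

## 4 Examples

For a Gaussian pair with unit variances and correlation $\rho\ge0$, take $D=(1-\rho)I$. Then $S_1(D)=2\rho/(1+\rho)$, and the objective in (3) equals the rate proved by Yu (2026a). In this case the same $D$ is optimal for Wyner's problem.

With three terminals the two optimizers can differ. Consider the Markov chain with precision matrix (6). The matrices $Z=\mathbf 1\mathbf 1^\top$, $\Gamma_{\rm cell}$ and $\Lambda_{\rm cell}$ satisfy (4), so $D=I$ is optimal and
$$T=\frac12\log\frac{28900}{2881}+\frac9{17}\approx1.682 .$$
For $D=I$ to solve Wyner's problem, some multiple of $\ell\ell^\top$ would need to have unit diagonal, which is impossible.

The construction in Section 3 exploits this difference. Because $\ell$ is not proportional to $\mathbf 1$, the vector $w$ can satisfy both $w^\top\ell=0$ and $w^\top\mathbf 1=1$. A bank therefore changes the coupling penalty of the core while leaving slack in its covariance constraint.

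## 5 Conclusion and Discussion

We have determined the exact common information of all Gaussian sources with at most four terminals, and of Gaussian graphical models on bipartite graphs or graphs of maximum degree three. For these sources a Gaussian latent effect plus independent noise is optimal. For general Gaussian sources the rate is uncomputable.

Two limitations remain. The number of terminals in Theorem 2 grows with the machine, so we do not know the smallest $k\ge5$ for which (3) fails, or whether the rate is computable for each fixed $k$. Also, the gap $t_1-t_0$ is very small, and the best computable approximation factor may be below two.

---

# Supplementary Materials

## S1 Table of Notation

| Notation | Description |
|---|---|
| $G$, $T$, $J$ | Common entropy, exact common information, Wyner's common information |
| $\Phi$ | Best rate from a Gaussian latent effect, defined in (3) |
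| $A^\circ$, $A^{(n)}$ | Block-diagonal part of $A$, and $A\otimes I_n$ |
| $K$, $B$ | Precision matrix, and $K-K^\circ$ |
| $S_n$ | Coupling penalty, defined in (1) |
| $h$, $\tau$ | Differential entropy, normalized trace |
| $A[x]$ | $\sum_{g,h}A_{gh}\langle x_g,x_h\rangle$ |

Symbols introduced within a proof are local to it. The parameters of Section 3 are used only in Section S5.

## S2 Proof of Proposition 1

We combine Wyner's soft covering, the truncation and splitting of Yu and Tan (2020), and a dyadic decomposition in the manner of Li and El Gamal (2017).

For a nonnegative function $f$ of mass at most one, let $G(f)$ be the infimum of $\sum_w a_w\log(1/a_w)$ over countable representations $f=\sum_w a_wf_w$. Each $f_w$ must be a probability density, or mass function, that factorizes over the terminals. This agrees with the common entropy when $f$ has mass one, and it is countably subadditive in $f$.

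**Lemma S1.** *Let $q=\mathbb E\,q_U$ be a positive mass function on a finite product set $\mathcal X$, where $q_u=\prod_iq_{u,i}$. Suppose that*
$$\log\{q_u(x)/q(x)\}\le\sum_i\varphi_{u,i}(x_i)\quad\text{whenever }q_u(x)>0,$$
*and that each $\varphi_{U,i}(X_i)$ is integrable with mean $R_i$. Then $\limsup_N G(q^{\otimes N})/N\le R:=\sum_iR_i$.*

*Proof.* Fix $\delta\in(0,1)$. For $u=(u_1,\dots,u_N)$, define the product function
$$g_u(x)=\prod_i\Big[\mathbf 1\Big\{\sum_t\varphi_{u_t,i}(x_{it})\le N(R_i+\delta)\Big\}\prod_tq_{u_t,i}(x_{it})\Big].$$
Then $g_u\le e^{N(R+k\delta)}q^{\otimes N}$. When the $u_t$ are independent copies of $U$, we have $\mathbb E g_u\le q^{\otimes N}$. The expected mass of $g_u$ tends to one by the law of large numbers.

Let $\bar g$ be the average of $L=\lceil e^{N\{R+(k+1)\delta\}}\rceil$ independent copies of $g_u$. By the Chernoff bound,
$$\Pr\{\bar g(x)>(1+\delta)q^{\otimes N}(x)\text{ for some }x\}\le|\mathcal X|^N\exp(-\delta^2e^{N\delta}/3)\to0 .$$
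By Markov's inequality, the mass of $\bar g$ is at least $1-\delta$ with probability tending to one.

For large $N$ we can therefore write $q^{\otimes N}$ as $\bar g/(1+\delta)$ plus a nonnegative remainder of mass at most $2\delta$. Splitting the remainder into point masses gives
$$G(q^{\otimes N})\le\log2+\log L+2\delta N\log|\mathcal X| .$$
Let $N\to\infty$ and then $\delta\to0$. ∎

**Lemma S2.** *Let $f\ge0$ have mass at most one and be supported on a unit lattice cube in $\mathbb R^m$. Suppose that on each dyadic subcube of side $2^{-j}$, the function $f$ is at most $L2^{-j}$ and is $L$-Lipschitz for the maximum norm. Then*
$$G(f)\le c_mL^{1-\theta}2^{-j/2},\qquad\theta=1/(2m+2),$$
*where $c_m$ depends only on $m$.*

*Proof.* Let $f_l$ equal the infimum of $f$ on each dyadic cube of side $2^{-l}$. Then $f=f_j+\sum_{l>j}(f_l-f_{l-1})$. The term of level $l$ is constant on each of $2^{lm}$ cubes, with values in $[0,2L2^{-l}]$. Uniform densities on cubes factorize. Since $a\log(1/a)\le a^{1-\theta}/\theta$,
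$$G(f)\le\theta^{-1}\sum_{l\ge j}2^{lm}\big(2L2^{-l(m+1)}\big)^{1-\theta}=\theta^{-1}(2L)^{1-\theta}\sum_{l\ge j}2^{-l/2}.\qquad∎$$

*Proof of Proposition 1.* Let $p$ be the density of $X^n$. Let $f_u$ be its conditional density given $U=u$, with mean $\mu_u$ and covariance $D_u$. By (2), $f_u$ factorizes and is a convolution with a fixed Gaussian density. Thus $p$ and all the $f_u$ share a Lipschitz constant $L$.

Fix $\delta>0$. Choose $\Gamma_u$ feasible in (1) with $\operatorname{tr}(\Gamma_uD_u)\le S_n(D_u)+\delta$. Taking the first suitable rational matrix in a fixed list makes this choice measurable. With $\xi=x-\mu_u$, the cross terms between terminals cancel in
$$\log\frac{f_u(x)}{p(x)}+\frac12\xi^\top(\Gamma_u-B^{(n)})\xi .$$
This expression therefore has the form $\sum_i\varphi_{u,i}(x_i)$, and it is at least $\log(f_u/p)$. Each summand is integrable, because the conditional densities are uniformly bounded, second moments are finite, and $\Gamma_u\succeq0$. The total mean is
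$$R=I(X^n;U)+\tfrac12\mathbb E\operatorname{tr}(\Gamma_UD_U).$$

Fix a box $Q=[-\rho,\rho)^{nd}$ with $\rho$ an integer. Let $\tilde f_u$ equal the infimum of $f_u$ on each dyadic cube of side $2^{-j}$ in $Q$, and zero outside $Q$. This function factorizes. Denote its mass by $z_u$, and let $q=\mathbb E\tilde f_U$ have mass $1-\alpha$.

Below, $o(1)$ refers to letting $j\to\infty$ and then $\rho\to\infty$. On $Q$ we have $0\le p-q\le L2^{-j}$. Hence $\alpha=o(1)$ and $\sup_Q\log(p/q)=o(1)$. Apply Lemma S2 at level $j$ to the unit cubes inside $Q$. Apply it at level $0$ to those outside $Q$, where $p$ and its gradient have Gaussian decay. This gives $G(p-q)=o(1)$.

The density $\hat q=q/(1-\alpha)$ is a mixture of the densities $\tilde f_u/z_u$, with the law of $U$ reweighted by $z_u/(1-\alpha)$. Let $\bar\varphi_{u,i}$ be the average of $\varphi_{u,i}$ over each small cube. Then
$$\log\frac{\tilde f_u/z_u}{\hat q}\le\sum_i\bar\varphi_{u,i}+\log\frac1{z_u}+\sup_Q\log\frac pq .$$
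The mean of the right side is $R+o(1)$, by dominated convergence and the bound $\mathbb E\{z_U\log(1/z_U)\}\le\alpha$. Applying Lemma S1 to the cube labels gives $\limsup_N G(\hat q^{\otimes N})/N\le R+o(1)$.

To generate $N$ copies of $X^n$, let the shared variable record whether each copy comes from $q$ or from $p-q$. Generate the first kind jointly and the second kind separately. This gives
$$G(p^{\otimes N})\le G(\hat q^{\otimes N})+N\{\alpha+G(p-q)\}.$$
Hence $nT\le R$, and letting $\delta\to0$ completes the proof. ∎

## S3 Proof of Proposition 2

We use the following result (Courtade and Wang, 2025, Theorem 1, with unit weights).

*Gaussian saturation.* Let $Q$ be a symmetric matrix on a direct sum of Euclidean spaces. Consider
$$\sum_ih(\mu_i)-\sup_\nu\int\xi^\top Q\xi\,d\nu ,$$
where $\nu$ ranges over couplings of $\mu_1,\dots,\mu_k$. Its supremum over centered, absolutely continuous $\mu_i$ with finite second moments equals its supremum over centered nondegenerate Gaussian $\mu_i$.

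*Proof.* Let $W$ make the terminals conditionally independent, and let $a_w=\Pr(W=w)>0$. The conditional law of $X^n$ is dominated by $p/a_w$. It therefore has a product density with bounded factors, and
$$a_w\prod_if_{w,i}(x_i)\le p(x)$$
almost everywhere. Averaging over products of small balls shows that this holds whenever each $x_i$ is a Lebesgue point of $f_{w,i}$. Thus it holds almost surely under every coupling of the conditional marginals.

Let $\mu_{w,i}$ be those marginals after centering. As in Yu and Tan (2020), take logarithms and integrate against a coupling. This gives
$$
\begin{aligned}
2\log(1/a_w)\ge{}&\log\det(2\pi\Sigma^{(n)})+\mathbb E\{(X^n)^\top K^{(n)}X^n\mid W=w\}\\
&-2\sum_ih(\mu_{w,i})+\sup_\nu\int\xi^\top B^{(n)}\xi\,d\nu .
\end{aligned}
$$
The second term averages to $nd$. The covariance $D_w=\operatorname{Cov}(X^n\mid W=w)$ is block diagonal, and $\mathbb ED_W\preceq\Sigma^{(n)}$. Hence $\mathbb E\operatorname{tr}(\Lambda^{(n)}D_W)\le n\operatorname{tr}(\Lambda\Sigma)$, and
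$$
\begin{aligned}
2H(W)\ge{}&n\log\det\Sigma-n\operatorname{tr}(\Lambda\Sigma)\\
&+\mathbb E\Big[nd\log(2\pi e)-2\sum_ih(\mu_{W,i})+\sup_\nu\int\xi^\top(B+\Lambda^\circ)^{(n)}\xi\,d\nu\Big].
\end{aligned}
$$
For Gaussian marginals with covariance blocks $D$, the bracket equals $\operatorname{tr}(\Lambda^{(n)}D)+S_n(D)-\log\det D$. By Gaussian saturation, the bracket is always at least the infimum of this expression over $\mathcal D_n$. Dividing by $n$ proves the claim. ∎

## S4 Proof of Theorem 1

**Proof of Part (i)**

For $W$ as in Section S3, let $\bar D\preceq\Sigma$ be the expected conditional covariance of a single letter, averaged over the $n$ letters. Subadditivity of entropy, the Gaussian maximum entropy bound and concavity of $\log\det$ give
$$H(W)\ge I(X^n;W)\ge\frac n2\log\frac{\det\Sigma}{\det\bar D}\ge nJ .$$
Proposition 1 with $n=1$ and $U=Y$ Gaussian gives $T\le\Phi$.

Let $D$ attain $J$, and let $\kappa_1,\dots,\kappa_d\in(0,1]$ be the eigenvalues of $KD$. The matrix $\Gamma=D^{-1}-K^\circ$ is feasible in (1). Hence
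$$S_1(D)\le\sum_j(1-\kappa_j)\le\min\Big\{d,\ -\sum_j\log\kappa_j\Big\}=\min\{d,2J\}.$$

**Proof of Part (ii)**

*Step 1: the certificate.* The minimum in (3) is attained, because $S_1$ is continuous and nonnegative and $-\log\det D$ diverges at singular $D$. Both $T$ and $\Phi$ are invariant under invertible linear maps within terminals. We may therefore assume that $D=I$ is a minimizer, so that $K\preceq I$.

Let $Z$ and $\Gamma$ solve the two programs in (1) at $D=I$. Complementary slackness gives $(\Gamma-B)Z=0$. We have $S_1(D)\le\operatorname{tr}(\Gamma D)$ for all $D$, with equality at $I$. Thus $I$ also minimizes the convex function $\operatorname{tr}(\Gamma D)-\log\det D$ subject to $D\preceq\Sigma$. This problem is strictly feasible, so it has a Lagrange multiplier $\Lambda\succeq0$. Its optimality conditions are the last two equations in (4).

From here on we use only (4) and $K\preceq I$. Put $\Omega=\Gamma-B\succeq0$ and drop the superscript $(n)$. We will show that for every $n$ and every $D\in\mathcal D_n$,
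$$\operatorname{tr}(\Lambda D)+S_n(D)-\log\det D\ge nd. \tag{S.1}$$
Proposition 2 then gives, in terms of the original $d\times d$ matrices,
$$2T\ge\log\det\Sigma-\operatorname{tr}\Lambda+d=\log\det\Sigma+\operatorname{tr}\Gamma .$$
The right side is twice the objective in (3) at $I$, so it is at least $2\Phi$. Together with Part (i), this proves the theorem and the remark after it.

*Step 2: bipartite graphs.* Partition all matrices by the two colour classes, and write $L=\frac12\log D=\operatorname{diag}(L_1,L_2)$. The entire function
$$\psi(z)=2\operatorname{tr}\big(B_{12}e^{zL_2}Z_{21}e^{zL_1}\big)$$
is bounded on vertical strips. By the three-lines theorem applied to $e^{\psi}$, the function $\chi(x)=\sup_y\operatorname{Re}\psi(x+\mathrm iy)$ is convex.

For $z=x+\mathrm iy$, put $E=\operatorname{diag}(e^{\bar zL_1},e^{zL_2})$. Let $C$ be the entrywise real part of $EZE^*$. Then
$$C\succeq0,\qquad C^\circ=e^{2xL},\qquad\operatorname{tr}(BC)=\operatorname{Re}\psi(z).$$
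The last identity uses $B_{11}=B_{22}=0$. Hence $\psi(x)\le\chi(x)\le S_n(e^{2xL})$ for real $x$.

At $x=0$, all three quantities equal $\operatorname{tr}\Gamma$. Convexity now gives
$$S_n(D)\ge\chi(1)\ge\psi(0)+\psi'(0).$$
By (4), $\psi'(0)=2\operatorname{tr}(LBZ)=2\operatorname{tr}(L\Gamma Z)=2\operatorname{tr}(L\Gamma)$. Since $D\succeq I+2L$, the left side of (S.1) is at least
$$\operatorname{tr}\{(\Lambda^\circ+\Gamma)(I+2L)\}-2\operatorname{tr}L=nd .$$

*Step 3: graphs of maximum degree three.* Now index blocks by terminals. By (4), $\Gamma_{ii}=\sum_jB_{ij}Z_{ji}$. This sum has at most three nonzero terms, and each $Z_{ji}$ is a contraction. Using $K^2\preceq K$, we obtain
$$\Gamma_{ii}^2\preceq3\sum_jB_{ij}B_{ji}\preceq3(K_{ii}-K_{ii}^2).$$
We also have $\Gamma=\Omega^\circ\succeq0$. The square root is operator monotone, so $\Gamma\preceq\{3K^\circ(I-K^\circ)\}^{1/2}$.

For $\kappa\in[0,1]$, we have $\sqrt{3\kappa(1-\kappa)}\le\sqrt3/2$ and $\kappa+\sqrt{3\kappa(1-\kappa)}\le3/2$. With $\omega=\sqrt3/2$ and $\theta=3/2$, it follows that
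$$\Omega^\circ\preceq\omega I,\qquad\Omega=\Gamma+K^\circ-K\preceq\theta I .$$

Put $t^*=\theta/(\theta-\omega)$ and $a(t)=\min(t,t^*)$. Let $V=a(D^{1/2})$, and take $C=VZV+D-V^2$ in (1). Since $\Omega Z=0$ and $Z^\circ=I$,
$$
\begin{aligned}
\operatorname{tr}(\Omega C)&=\operatorname{tr}\{\Omega(V-I)Z(V-I)\}+\operatorname{tr}\{\Omega^\circ(D-V^2)\}\\
&\le\theta\operatorname{tr}(V-I)^2+\omega\operatorname{tr}(D-V^2).
\end{aligned}
$$
Also $\operatorname{tr}(\Lambda D)+\operatorname{tr}(BC)=\operatorname{tr}D-\operatorname{tr}(\Omega C)$. Summing over the eigenvalues of $D^{1/2}$, it suffices to prove that
$$f(t):=t^2-1-2\log t-\theta\{a(t)-1\}^2-\omega\{t^2-a(t)^2\}\ge0\qquad(t>0).$$

For $t\ge t^*$,
$$f(t)=(1-\omega)t^2-1-2\log t+\frac{\theta\omega}{\theta-\omega}\ge\log\Big(1-\frac{\sqrt3}2\Big)+\frac{3(1+\sqrt3)}4>0,$$
because the last two terms exceed $-2.02$ and $2.04$ respectively.

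For $t<t^*$, we have $f'(t)=(t-1)(2-t)/t$. Thus $f$ decreases to $f(1)=0$, increases on $[1,2]$, and decreases on $[2,t^*]$ to $f(t^*)>0$. This proves (S.1). ∎

## S5 Proof of Theorem 2

### S5.1 Proof of Lemma 1

We use $\mathrm{MIP}^*=\mathrm{RE}$ in its synchronous form (Ji et al., 2020; see also Mastel and Slofstra, 2024, Theorem 3.2).

*The game theorem.* From a Turing machine one can compute a two-player game with finite question and answer sets and a rational question distribution $\mu$, with the following properties. If the machine halts, there are finite-dimensional projective measurements $(\Pi_{xa})_a$ whose correlation $\tau(\Pi_{xa}\Pi_{yb})$ wins with probability one. Otherwise every finite-dimensional entangled strategy loses with probability at least $1/2$.

*Proof of Lemma 1.* Take one projection $\Pi_{xa}$ for each question and answer, and one more projection $\Pi_0$. Let $m$ be their total number. Define a rational quadratic form by
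$$
\begin{aligned}
Q[\Pi]={}&\sum_{x,y}\mu(x,y)\sum_{(a,b)\text{ losing}}\tau(\Pi_{xa}\Pi_{yb})\\
&+\sum_x\Big\|\Pi_0-\sum_a\Pi_{xa}\Big\|^2+\sum_{x,a}\tau(\Pi_{xa}^2-\Pi_{xa}\Pi_0).
\end{aligned}
$$
The last summand equals $\|\Pi_{xa}(I-\Pi_0)\|^2$, so all terms are nonnegative.

If the machine halts, the winning measurements and $\Pi_0=I$ give $Q[\Pi]=0$. Regarding complex matrices as real matrices of twice the size preserves these normalized traces.

Suppose it does not halt, and put $\theta=1/(24m^3)$. Assume for a contradiction that $|\Pi|>0$ and $Q[\Pi]\le e^2$, where $e=\theta|\Pi|$. Then $\|\Pi_{xa}\|^2\le\tau(\Pi_0)+e^2$, so
$$|\Pi|^2\le m\{\tau(\Pi_0)+e^2\}. \tag{S.2}$$
In particular $\Pi_0\ne0$.

We round the projections to measurements on the range of $\Pi_0$. Put $E_{xa}=\Pi_0\Pi_{xa}\Pi_0$ and $E_x=\sum_aE_{xa}$. Then $\|E_{xa}-\Pi_{xa}\|\le2e$ and $\|E_x-\Pi_0\|\le e$.

On this range let $R_x=\max(E_x,1)^{-1/2}$, so that $\|R_x-\Pi_0\|\le e$. The positive matrices $R_xE_{xa}R_x$ lie within $2e$ of $E_{xa}$ and sum to $\min(E_x,1)$. Add the positive deficit $\Pi_0-\min(E_x,1)$, whose norm is at most $e$, to one of them. We obtain positive operator-valued measurements $(E'_{xa})_a$ with
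$$\|E'_{xa}-\Pi_{xa}\|\le5e,\qquad\|E'_{xa}\|\le|\Pi| .$$

On a maximally entangled state they produce the correlation $\tau(E'_{xa}E'_{yb})/\tau(\Pi_0)$. It loses with probability at least $1/2$, so
$$\tau(\Pi_0)/2\le e^2+10m^2e|\Pi|\le11m^2\theta|\Pi|^2 .$$
With (S.2) this gives $1\le23m^3\theta$, a contradiction.

Thus $Q[\Pi]\ge\theta^2|\Pi|^2$ in the non-halting case. Choose an integer $c\ge\max(1,\|Q\|_{\rm op})$, and put $A=Q/c$ and $\delta=\theta^2/(16c)$. ∎

### S5.2 Eliminating the banks

We first check the covariance matrix. We have $\frac18I\preceq K_{\rm core}\preceq\frac14I$ and $K_{\rm cell}\succeq\frac18I$. The block of $K$ between the core and all the cells has squared Frobenius norm $33\gamma/M\le16^{-2}$. Hence $K\succeq I/16$.

That block annihilates the vector $\ell$ of each cell. On $\ell^\perp$ we have $I-K_{\rm cell}\succeq\frac{18}{85}I$, and $\frac12I-K_{\rm core}\succeq\frac14I$. Therefore $K\preceq I-\frac12I_{\rm core}$, where $I_{\rm core}$ projects onto the core coordinates. Consequently
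$$I+I_{\rm core}\preceq\Sigma\preceq16I,\qquad\Sigma\ell=\ell\ \text{ for each cell's vector }\ell. \tag{S.3}$$

For $D\in\mathcal D_n$, define a function of the core blocks alone by
$$F(D)=\max\Big\{B_{\rm core}[\xi]+2\sum_j\langle\eta_j,y_j\rangle\Big\},\qquad\eta_j=\sum_ab^j_a\xi_a .$$
The maximum is over jointly distributed centered vectors with $\operatorname{Cov}(\xi_a)=D_a$ and $\operatorname{Cov}(y_j)=I$. Allowing $\operatorname{Cov}(y_j)\preceq I$ gives the same value, since independent noise can be added to $y_j$. Put $\lambda=165\gamma/M$.

**Lemma S3.** *Let $v$ range over cell terminals and $a$ over core terminals.*

*(i) If every $D_v=I$, then*
$$S_n(D)/n\le\tfrac{18}{17}\bar M+F(D)+\lambda\sum_a\tau(D_a).$$

*(ii) For every $D\in\mathcal D_n$, with $\Lambda_{vv}$ the corresponding diagonal entry of $\Lambda_{\rm cell}$,*
$$\sum_v\tau(\Lambda_{vv}D_v-\log D_v)+S_n(D)/n\ge3\bar M+F(D)-\lambda\sum_a\tau(D_a).$$

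*Proof.* By Cauchy–Schwarz, $\sum_j\|\eta_j\|^2\le\gamma\sum_a\tau(D_a)$. A cell of bank $j$ with variables $x=(x_1,x_2,x_3)$ contributes
$$B_{\rm cell}[x]+\frac2M\Big\langle\eta_j,\sum_lw_lx_l\Big\rangle$$
to the coupling objective.

For (i), use (7) and $\operatorname{tr}\Gamma_{\rm cell}=18/17$ to write this contribution as
$$\frac{18}{17}+\frac2M\langle\eta_j,x_2\rangle-\sum_{l=1,3}\Big\{\frac9{34}\|x_l-x_2\|^2+\frac4M\langle\eta_j,x_l-x_2\rangle\Big\}.$$
Completing squares bounds it above by
$$\frac{18}{17}+\frac2M\langle\eta_j,x_2\rangle+\frac{31}{M^2}\|\eta_j\|^2 .$$
Sum over the cells, and let $y_j$ be the average of $x_2$ over bank $j$. Its covariance is at most $I$, which proves (i).

For (ii), start from vectors attaining $F(D)$. In a cell of bank $j$, put $V_l=D_l^{1/2}-I$ and $x_l=(I+V_l)y_j$. Use $-\log D_l\succeq-2V_l$. The terms linear in $\tau(V_l)$ cancel, since $B_{\rm cell}\mathbf 1=\Gamma_{\rm cell}\mathbf 1$ and $\Lambda_{\rm cell}^\circ+\Gamma_{\rm cell}=I$. The cell's total contribution to the left side is therefore at least
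$$3+(I-\Gamma_{\rm cell}+B_{\rm cell})[V]+\frac2M\langle\eta_j,y_j\rangle-\frac{2\sqrt{33}}M\|\eta_j\|\,|V| .$$
By (7), the quadratic term is at least $|V|^2/5$. Completing the square gives the lower bound
$$3+\frac2M\langle\eta_j,y_j\rangle-\frac{165}{M^2}\|\eta_j\|^2 .$$
Summing over the cells proves (ii). ∎

### S5.3 Analysis of the core

Put $F_0=\mathbf 1^\top B_{\rm core}\mathbf 1+2\sum_j\mathbf 1^\top b^j$. For a tuple $x$ indexed by core terminals, let $\bar x_g=N^{-1}\sum_ix_{(g,i)}$. Then
$$B_{\rm core}[x]=-\beta N\,P[\bar x]+\frac\beta N\sum_{a=(g,i)}P_{gg}\|x_a\|^2,\qquad0\preceq P\preceq2I. \tag{S.4}$$

**Lemma S4.** *(i) If the machine does not halt, then $F(D)-\sum_a\tau(\log D_a)\ge F_0$ for every $n$ and every $D\in\mathcal D_n$.*

*(ii) Let $\Pi$ be a tuple of projections with $A[\Pi]=0$, possibly all zero. If $D_{(g,i)}=I+(s^2-1)\Pi_g$, then*
$$F(D)\le F_0+N(2\log s-5)|\Pi|^2 .$$

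**Proof of Part (i)**

Put $v(t)=\min(t-1,1/\beta)$ and $V_a=v(D_a^{1/2})$. Let $y_0$ be standard normal. Let $\xi_a$ be $(I+V_a)y_0$ plus its own independent Gaussian noise with covariance $D_a-(I+V_a)^2$. Finally, put $y_a=D_a^{-1/2}\xi_a$. The definition of $b^0$ gives
$$F(D)-F_0\ge\sum_a\tau\Big\{2\Big(1-\frac1s\Big)V_a+\frac2s(D_a^{1/2}-I)\Big\}+B_{\rm core}[V].$$
By (S.4) and convexity, $B_{\rm core}[V]\ge-\beta\sum_iP[(V_{(g,i)})_g]$. We may therefore fix $i$ and drop it from the notation. It suffices to prove
$$\sum_g\tau\{u(D_g^{1/2})\}+\beta\delta A[V]\ge0, \tag{S.5}$$
where
$$u(t)=-2\log t+2(1-1/s)v(t)+2(t-1)/s-\beta v(t)^2 .$$

For $t\le1+1/\beta$, we have $u=2\{v-\log(1+v)\}-\beta v^2$. The ratio
$$\frac{v-\log(1+v)}{v^2}=\int_0^1\frac{z\,dz}{1+zv}$$
decreases in $v>-1$, and it is at least $3\beta/4$ at $v=1/\beta$. Hence $\beta u(t)\ge\{\beta v(t)\}^2/2$ on this range.

For $t>1+1/\beta$, use $t/s-\log t\ge1-\log s$ and (5) to get
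$$u(t)=2\Big(\frac ts-\log t\Big)+\frac1\beta-\frac2s\Big(1+\frac1\beta\Big)\ge\frac1\beta-2\log s\ge-24 .$$
Hence $\beta u(t)\ge-12\delta^2$ on this range.

Let $\Pi_g$ be the spectral projection of $D_g^{1/2}$ onto $(1+1/\beta,\infty)$. Write $\beta V_g=\Pi_g+R_g$, where $R_g=\beta V_g(I-\Pi_g)$. By Lemma 1 (ii) and $\|A\|_{\rm op}\le1$, the left side of (S.5), multiplied by $\beta$, is at least
$$
\begin{aligned}
\tfrac12|R|^2-12\delta^2|\Pi|^2+\delta A[\Pi+R]
&\ge(\tfrac12-\delta)|R|^2-2\delta|\Pi||R|+4\delta^2|\Pi|^2\\
&\ge(|R|/2-2\delta|\Pi|)^2\ge0 .
\end{aligned}
$$

**Proof of Part (ii)**

Take any admissible vectors in the definition of $F$. The cross-covariance of $D_a^{-1/2}\xi_a$ and $y_a$ is a contraction. Hence, for $a=(g,i)$,
$$2\langle\eta_a,y_a\rangle\le\frac2s\tau(D_a^{1/2})\le\frac2s+2\tau(\Pi_g).$$
With $e_a=\xi_a-y_0$, the objective minus $F_0$ is therefore at most
$$2N|\Pi|^2+2(1-1/s)\sum_a\langle e_a,y_0\rangle+B_{\rm core}[e].$$

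Insert (S.4), and split $e_a$ along $\Pi_g$ and $\Pi_g^\perp=I-\Pi_g$. The vectors $\Pi_g^\perp\xi_a$ and $\Pi_g^\perp y_0$ have equal norms, so
$$2\langle\Pi_g^\perp e_a,y_0\rangle=-\|\Pi_g^\perp e_a\|^2 .$$
As $1-1/s\ge2\beta/N$, these terms absorb the $\Pi_g^\perp$ part of the diagonal sum in (S.4). For the other part, use $\|\Pi_ge_a\|^2\le4s^2\tau(\Pi_g)$ and $s^2=N$.

Put $\pi_g=\Pi_gy_0$ and $\rho_g=\beta\bar e_g-\pi_g$. The upper bound becomes
$$(2+8\beta)N|\Pi|^2+\frac N\beta\Big\{2\Big(1-\frac1s\Big)\sum_g\langle\pi_g+\rho_g,\pi_g\rangle-P[\pi+\rho]\Big\}.$$
Here $|\pi|=|\Pi|$, $A[\pi]=A[\Pi]=0$ and $1/s\le\delta$. The expression in braces is thus at most
$$|\pi|^2-(1-\delta)|\rho|^2+4\delta|\pi||\rho|\le(1+6\delta^2)|\Pi|^2 .$$
The total is at most $N(2\delta^{-2}+15)|\Pi|^2$, and (5) completes the proof. ∎

### S5.4 Embedding private randomness in a Gaussian matrix

The projections in the halting case have no computable size bound. The next lemma lets us use them with a probability that does not depend on their size.

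**Lemma S5.** *For integers $q,L\ge1$, put*
$$p=q(q+1)/2,\qquad c_1=18q^2L^4,\qquad c_2=11q^2(4q)^p .$$
*Let $\zeta$ be a random $q\times r$ matrix with independent rows. Suppose each row is a linear combination of its own fixed orthonormal vectors, with independent centered coefficients bounded by $L$ in absolute value. Let $n=c_1r$. Then there is a random $q\times(n-r)$ matrix $\mu$, independent of $\zeta$, with the following property. For an independent Haar orthogonal $n\times n$ matrix $\Theta$, the law of $(\zeta,\mu)\Theta$ is at most $c_2$ times the standard Gaussian law on $\mathbb R^{q\times n}$.*

*Proof.* Both laws are invariant under right multiplication by orthogonal matrices. They therefore have the same conditional law given the $q\times q$ Gram matrix of the rows. It suffices to compare the laws of the Gram matrices.

Put $\nu=n-q-1\ge16q^2L^4r$, and write a Gram matrix as $\nu I+\sqrt\nu\,y$. Give symmetric matrices the Frobenius norm, and let $v_p$ be the volume of its unit ball.

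For the Gaussian law, the Wishart density shows that the density $f$ of $y$ satisfies
$$\frac{f(y)}{f(0)}=\exp\Big[\frac\nu2\sum_j\Big\{\log\Big(1+\frac{y_j}{\sqrt\nu}\Big)-\frac{y_j}{\sqrt\nu}\Big\}\Big]\le1,$$
where the $y_j$ are the eigenvalues of $y$. The second moment is
$$\mathbb E\|y\|_F^2=\{nq(q+1)+q(q+1)^2\}/\nu\le5q^2 .$$
The ball of radius $4q$ thus has probability at least $1/2$, which gives $f(0)\ge\{2v_p(4q)^p\}^{-1}$. Since $\log(1+x)-x\ge-x^2$ for $|x|\le1/2$,
$$f(y)\ge\frac{\exp(-\|y\|_F^2/2)}{2v_p(4q)^p}\qquad\text{when }\|y\|_{\rm op}\le\sqrt\nu/2. \tag{S.6}$$

Now put $\Delta=(\zeta\zeta^\top-\mathbb E\zeta\zeta^\top)/\sqrt\nu$. Apply Hoeffding's inequality to each entry, conditioning on one row for an off-diagonal entry. This gives $\Pr(|\Delta_{ab}|\ge t)\le2\exp\{-t^2\nu/(2rL^4)\}$, and hence
$$\Pr(\|\Delta\|_F\ge t)\le2q^2e^{-t^2}.$$
We also have the deterministic bound $\|\Delta\|_{\rm op}\le qrL^2/\sqrt\nu\le\sqrt\nu/16$.

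Let $\Delta_0$ be uniform on the unit Frobenius ball and independent of $\zeta$. The matrix $\nu I-\mathbb E\zeta\zeta^\top+\sqrt\nu\,\Delta_0$ is positive definite. Let $\mu$ be its square root, padded with zero columns.

The Gram matrix of $(\zeta,\mu)$ then corresponds to $y=\Delta+\Delta_0$, which satisfies $\|y\|_{\rm op}\le\sqrt\nu/2$. Its density at $y$ is at most
$$v_p^{-1}\Pr(\|\Delta\|_F\ge\|y\|_F-1)\le2q^2v_p^{-1}\exp(1-\|y\|_F^2/2).$$
Comparison with (S.6) proves the lemma. ∎

### S5.5 Completion of the proof

Take $c_1,c_2$ from Lemma S5 with $q=mN$ and $L=2s$, and put $\alpha=1/(c_1c_2)$. These numbers are computable from the machine and do not depend on $M$. Choose $M\ge8448\gamma$ large enough that $16q\lambda\le\alpha$. Define
$$t_*=\log\det\Sigma+\tfrac{18}{17}\bar M+F_0 .$$

**The machine does not halt.** Apply Proposition 2 with $\Lambda$ equal to $\Lambda_{\rm cell}$ on each cell, $\lambda I$ on the core, and zero elsewhere. By (S.3),
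$$\operatorname{tr}(\Lambda\Sigma)\le\tfrac{33}{17}\bar M+16q\lambda .$$
By Lemmas S3 (ii) and S4 (i), the infimum in Proposition 2 is at least $3\bar M+F_0$. Therefore
$$2T(\Sigma)\ge t_*-\alpha. \tag{S.7}$$

**The machine halts.** Take the projections from Lemma 1 (i) and restrict them to the span of their ranges. If this span has dimension $r$, then
$$R:=\sum_g\operatorname{rank}\Pi_g\ge r\ge1 .$$
For $a=(g,i)$, let row $a$ of $\zeta$ lie in the range of $\Pi_g$. Give it independent coordinates, in an orthonormal basis of that range, that are uniform on $[-\sqrt{3(s^2-1)},\sqrt{3(s^2-1)}]$. Take the rows independent, and put $n=c_1r$.

By Lemma S5, a standard Gaussian $q\times n$ matrix $\Xi$ can be generated using a coin. On heads, which has probability $1/c_2$, set $\Xi=(\zeta,\mu)\Theta$. On tails, draw $\Xi$ from the normalized remainder of the Gaussian law. By (S.3) we can write
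$$X^n=Y'+\Xi+\epsilon$$
with independent summands. Here $\epsilon\sim N(0,I)$, the matrix $\Xi$ occupies the core coordinates, and $Y'\sim N\{0,(\Sigma-I-I_{\rm core})^{(n)}\}$.

Let $U$ record $Y'$ and the coin, together with $(\mu,\Theta)$ on heads and $\Xi$ on tails. The rows of $\zeta$ remain independent given $U$, so this is an instance of model (2).

On tails, the conditional law of $X^n$ is Gaussian with covariance $I$. On heads, the same holds at the cell terminals. Core terminal $(g,i)$ then has covariance $I+(s^2-1)\tilde\Pi_g$, where
$$\tilde\Pi_g=\Theta^\top(\Pi_g\oplus0)\Theta,\qquad A[\tilde\Pi]=0,\qquad|\tilde\Pi|^2=R/n .$$

Adding independent noise cannot decrease entropy. On heads, each of the $NR$ uniform coordinates therefore raises the conditional entropy above its standard Gaussian value by at least
$$\frac12\log\frac{12(s^2-1)}{2\pi e}\ge\frac{2\log s-1}2 .$$
It follows that
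$$2I(X^n;U)\le n\log\det\Sigma-NR(2\log s-1)/c_2 .$$

Apply Lemmas S3 (i) and S4 (ii), using zero projections on tails. The expected conditional covariance is at most $\Sigma^{(n)}\preceq16I$, so
$$\mathbb E\,S_n\{\operatorname{Cov}(X^n\mid U)\}\le n\big(\tfrac{18}{17}\bar M+F_0+16q\lambda\big)+NR(2\log s-5)/c_2 .$$
Proposition 1 now gives
$$2T(\Sigma)\le t_*+\alpha-\frac{4NR}{nc_2}\le t_*-3\alpha. \tag{S.8}$$

The matrix $\Sigma$ and the number $\alpha$ are rational, and $t_*$ can be computed to any accuracy. We can therefore compute rationals $t_0<t_1$ strictly between $(t_*-3\alpha)/2$ and $(t_*-\alpha)/2$. Inequalities (S.7) and (S.8) prove Theorem 2. ∎
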